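\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notations}[theorem]{Notations}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cB{\mathcal B}
\def\cA{\mathcal A}
\def\bo{{\bf o}}
\def\bP{{\bf P}}
\def\e{\varepsilon}
\def\Lip{{\rm Lip}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\centerline{\Large On the rate of mixing of negatively curved manifolds with cusps}
\vspace{3mm}
\centerline{Claude. Autonomous unpublished manuscript}
\bigskip

{\small {\bf Abstract.} We determine the polynomial rate of mixing of the measure of maximal entropy of any geometrically finite manifold with cusps and pinched negative curvature. Let $\tau(t)$ be the mass lying at distance more than $t/2$ from the origin. Correlations are $O(t^{-\beta})$ if and only if $\tau(t)$ is, and $\tau(t)$ then gives the second term of their expansion. In particular the parabolic gap condition implies superpolynomial mixing. For the exotic Schottky groups of Peign\'e with finite measure we obtain the exact rate, which can be any negative power of $t$, and an equivalent of the remainder in Roblin's orbital counting theorem. The proof uses Ruelle operators built from a partition of unity, and an estimate on the fine distribution of parabolic orbits.}

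\section{Introduction}

Let $X$ be a smooth Hadamard manifold of dimension $N\geq2$ with pinched negative curvature, scaled so that the sectional curvature lies in $[-B^2,-1]$. We fix an origin $\bo\in X$ and a discrete, torsion-free, non-elementary group $\Gamma$ of isometries of $X$. We write $\Lambda$ for its limit set, $M=X/\Gamma$ for the quotient, $(\phi_t)$ for the geodesic flow and $|\gamma|=d(\bo,\gamma\bo)$. The {\it critical exponent} $\delta$ is the abscissa of convergence of the Poincar\'e series $\sum_\gamma e^{-s|\gamma|}$, and $\Gamma$ is {\it divergent} if this series is infinite at $s=\delta$.

Let $(\sigma_x)_{x\in X}$ be a Patterson density on $\Lambda$, let $\sigma=\sigma_\bo$, and let $(\cdot|\cdot)$ be the Gromov product based at $\bo$. The measure $e^{2\delta(\xi|\eta)}d\sigma(\xi)\,d\sigma(\eta)\,dt$ on $T^1X$ induces the {\it Patterson--Sullivan measure} $m$ on $T^1M$. The flow has a measure of maximal entropy exactly when $m$ is finite, and that measure is then proportional to $m$ (\cite{OP}, see also \cite{LL}).

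We assume that $\Gamma$ is geometrically finite \cite{Bow} and has $k\geq1$ cusps. They correspond to maximal parabolic subgroups $P_1,\dots,P_k$, with fixed points $\xi_1,\dots,\xi_k$. Dal'Bo, Otal and Peign\'e \cite{DOP} proved that $m$ is finite if and only if $\Gamma$ is divergent and
\begin{equation}\label{DOP}
\sum_{p\in P_j}|p|\,e^{-\delta|p|}<+\infty\qquad(1\leq j\leq k).
\end{equation}
This is the case under their {\it parabolic gap condition} (PGC), which asks that each $P_j$ have exponent smaller than $\delta$. Peign\'e \cite{P} constructed divergent Schottky groups without this gap, called {\it exotic}, for which $m$ can be finite or infinite. Examples among surfaces of finite area are given in \cite{DPPS}. When $m$ is infinite, the leading term of the orbital function has been found for families of Schottky groups by Vidotto \cite{V} and by Peign\'e, Tapie and Vidotto \cite{PTV}.

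Here we study the case where $m$ is finite, and {\bf we scale $\sigma$ so that $m$ is a probability}. A parabolic element forces the length spectrum to be non-arithmetic \cite{DP}. The theorems of Babillot \cite{Ba} and Roblin \cite{Ro} therefore give
\begin{align}
{\bf C}_t(f_1,f_2)&:=\int f_1\cdot f_2\circ\phi_t\,dm\ \longrightarrow\ m(f_1)m(f_2),\label{mixing}\\
N_\Gamma(x,x',R)&:=\#\{\gamma: d(x,\gamma x')\leq R\}=(c_{x,x'}+o(1))\,e^{\delta R},\qquad c_{x,x'}=\frac{\|\sigma_x\|\,\|\sigma_{x'}\|}{\delta}.\label{roblin}
\end{align}
When $X$ is a symmetric space, the mixing is exponential, by work of Li and Pan \cite{LP} and Khalil \cite{Kh}. For compact manifolds of variable curvature, rates of mixing go back to Dolgopyat \cite{D1,D2}. For general cusps of variable curvature we know of no published rate in (\ref{mixing}) or (\ref{roblin}), even under PGC, and of none for an exotic group.

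We show that both rates are governed by the function
$$
\tau(t):=m\bigl\{v\in T^1M:\ v\text{ is based at distance more than }t/2\text{ from the image of }\bo\bigr\}.
$$
No hypothesis is made on the shape or the rank of the cusps, on the pinching constant or on the derivatives of the curvature.

\begin{theorem}\label{thmA}
Let $\Gamma$ be geometrically finite, with at least one cusp and finite Patterson--Sullivan measure. For every $\beta>0$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\tau(t)=O(t^{-\beta})$.
\item[(ii)] ${\bf C}_t(f_1,f_2)=m(f_1)m(f_2)+O(t^{-\beta})$ for all $f_1,f_2\in C_c^\infty(T^1M)$.
\item[(iii)] The estimate in (ii) holds for one such pair with $m(f_1)m(f_2)\neq0$.
\end{enumerate}
When they hold, one has for all $f_1,f_2\in C_c^\infty(T^1M)$ and all $\beta'<\beta+1$
\begin{equation}\label{expansion}
{\bf C}_t(f_1,f_2)=m(f_1)m(f_2)\bigl(1+\tau(t)+O(t^{-2\beta})\bigr)+O(t^{-\beta'}).
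\end{equation}
In particular, under PGC the flow mixes faster than any power of $t$.
\end{theorem}

Condition (i) can be read on the parabolic groups. By Lemma \ref{mass}, it means that $\sum_{p\in P_j,\,|p|>t}e^{-\delta|p|}=O(t^{-\beta-1})$ for every $j$.

Set $N_P(R)=\#\{p\in P:|p|\leq R\}$. The group is exotic when $\limsup\frac1R\log N_{P_j}(R)=\delta$ for some $j$. We call the cusp {\it fully dominant} if $\frac1R\log N_{P_j}(R)$ converges to $\delta$.

\begin{theorem}\label{thmB}
Let $\Gamma$ be as in Theorem \ref{thmA}, with $\tau(t)=O(t^{-\beta})$. Then, for some $\kappa>0$, one has $N_\Gamma(x,x',R)=c_{x,x'}e^{\delta R}(1+O(R^{-\kappa}))$. If some cusp is fully dominant, then for all $\beta'<\beta+1$
\begin{equation}\label{counting}
N_\Gamma(x,x',R)=c_{x,x'}\,e^{\delta R}\bigl(1+\tau(R)+O(R^{-2\beta}+R^{-\beta'})\bigr),
\end{equation}
and (\ref{expansion}) holds for all compactly supported Lipschitz functions.
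\end{theorem}

Thus Roblin's formula becomes more accurate when the total mass of $m$, by which it is normalized, is replaced by the mass of the ball of radius $R/2$ in $M$. For the groups of \cite{P} the two theorems give exact equivalents.

\begin{corollary}\label{cor}
For every $N\geq2$ and $\beta>0$ there is an exotic Schottky group in dimension $N$, with $m$ finite, such that $\tau(t)\asymp t^{-\beta}$ and
$$
\lim_{t\to+\infty}\frac{{\bf C}_t(f_1,f_2)-m(f_1)m(f_2)}{\tau(t)}=m(f_1)m(f_2),\qquad
\lim_{R\to+\infty}\frac{e^{-\delta R}N_\Gamma(x,x',R)-c_{x,x'}}{\tau(R)}=c_{x,x'}
$$
for all compactly supported Lipschitz functions $f_1,f_2$ and all $x,x'\in X$.
\end{corollary}

Expansions of the form (\ref{expansion}) come from the operator renewal theory of Sarig \cite{Sa} and Gou\"ezel \cite{Go}, which Melbourne and Terhesiu \cite{MT} extended to continuous time. Renewal methods for orbit counting are due to Lalley \cite{La}. For flows this theory requires a Markov structure and a hypothesis excluding approximate eigenfunctions at high frequency. Neither is available for a general geometrically finite group. We replace the first by a partition of unity, in the spirit of Ruelle \cite{Ru}. We deduce the second from a property shared by all parabolic groups. A fully dominant cusp even yields a subpolynomial bound on the resolvent, and this is what allows us to count in balls without smoothing. The method does not give exponential mixing under PGC.

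Section 2 proves the estimate on parabolic orbits. In Section 3 we construct the Ruelle operators and study them on the line $\Re s=\delta$. Section 4 contains the proofs of the theorems. It ends with a complement, valid whether $m$ is finite or not, which expresses the Poincar\'e series of $\Gamma$ in terms of those of its cusps.

\begin{notations}
The letters $c,C$ denote positive constants which may change from line to line, and $f\asymp g$ means $cg\leq f\leq Cg$ for large values of the variable. We set $\br y=1+|y|$ and $\widehat f(\zeta)=\int_\R f(t)e^{-\zeta t}dt$, so that $y\mapsto\widehat f(iy)$ is the Fourier transform. Functions on $\R^+$ are extended by $0$.
\end{notations}

\section{On the fine distribution of parabolic orbits}

\subsection{A metric on the closure of the orbit}

For $x,y\in X\cup\partial X$ let $D(x,y)=e^{-(x|y)}$. Since $X$ is CAT$(-1)$, it is strongly hyperbolic \cite{NS}, which means that
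\begin{equation}\label{ptolemy}
D(x,y)D(z,w)\leq D(x,z)D(y,w)+D(x,w)D(y,z).
\end{equation}
Taking $w=\bo$ gives the triangle inequality. So $D$, set equal to $0$ on the diagonal, makes
$$Z:=\Gamma\bo\cup\Lambda$$
a compact metric space, on which every function $D(x,\cdot)$ is $1$-Lipschitz. Let $\Lip$ be the space of complex Lipschitz functions on $Z$, with Lipschitz constant $[\varphi]$ and norm $\|\varphi\|=|\varphi|_\infty+[\varphi]$.

For $g\in\Gamma$ set $b(g,z)=|g|-2(g^{-1}\bo|z)$. When $z\in X$ this is $d(\bo,gz)-d(\bo,z)$. Hence
$$
b(gg',z)=b(g,g'z)+b(g',z),\qquad D(gz,gz')=e^{-\frac12(b(g,z)+b(g,z'))}D(z,z').
$$
The conformality of $\sigma$ reads $\int\varphi(gz)e^{-\delta b(g,z)}d\sigma(z)=\sigma(\varphi)$. The next fact follows at once from these formulas.

\begin{fact}\label{shadow}
On the set $U_\rho(g):=\{z\in Z:(g^{-1}\bo|z)\leq\rho\}$, the function $b(g,\cdot)$ is $2e^\rho$-Lipschitz with values in $[\,|g|-2\rho,|g|\,]$, the map $g$ is $e^{2\rho-|g|}$-Lipschitz, and $D(gz,g\bo)\leq e^{\rho-|g|}$.
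\end{fact}

Let $P\subset\Gamma$ be a parabolic group fixing $\xi$. It preserves the horospheres centered at $\xi$, so $(p\bo|\xi)=|p|/2$ for $p\in P$. The triangle inequality for $p^{-1}\bo$, $\xi$ and $q\bo$ then gives
\begin{equation}\label{subadd}
e^{|pq|/2}\leq e^{|p|/2}+e^{|q|/2}\qquad(p,q\in P).
\end{equation}

Finally, consider two geodesics which converge to a point of $\partial X$ and lie at each time on a common horosphere centered there. By comparison with constant curvature $-1$ and $-B^2$ (see \cite{HI}), their distance $r(t)$ satisfies, for $t\leq t'$,
\begin{equation}\label{compare}
\sinh\frac{r(t')}2\leq e^{t-t'}\sinh\frac{r(t)}2,\qquad
\sinh\frac{Br(t')}2\geq e^{B(t-t')}\sinh\frac{Br(t)}2 .
\end{equation}

\subsection{Parabolic lengths are spread at every scale}

Non-arithmeticity comes from the fact that $|p^{n+1}|-|p^n|$ tends to $0$. We need more: differences of any prescribed size $\e$ must occur for a fixed proportion of the elements of a ball of radius $O(\log\frac1\e)$.

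\begin{proposition}\label{spread}
Let $P\subset\Gamma$ be a non-trivial parabolic group. There is $C\geq1$ such that, for every small $\e>0$, one can find $q\in P$, a number $R\in[4\log\frac1\e+2,\ C\log\frac1\e]$ and at least $N_P(R)/C$ elements $p\in P$ with
$$
R-2\leq|p|\leq R+C\qquad\text{and}\qquad \e/2\leq|pq|-|p|\leq C\e .
$$
\end{proposition}

\begin{proof}
Let $x_t$ be the point of $[\bo,\xi)$ at distance $t$ from $\bo$. For $q\in P$, the function $r_t(q)=d(x_t,qx_t)$ satisfies (\ref{compare}). We look for an element which acts near some $x_t$ almost as a translation of length $\e$.

\smallskip\noindent{\it Step 1: the rotation part.} As in the theory of almost flat manifolds \cite{BK}, define an isometry $O_t(q)$ of $T_\bo X$ as follows: transport a vector to $x_t$, apply $dq$, transport along $[qx_t,x_t]$, and transport back to $\bo$. For $t<t'$, the maps $O_t(q)$ and $O_{t'}(q)$ differ by the holonomy of the quadrilateral $x_t,x_{t'},qx_{t'},qx_t$. This loop bounds the surface ruled by the segments $[x_u,qx_u]$. By convexity of the norm of Jacobi fields, its area is at most $\int_t^{t'}r_u(q)\,du\leq2\sinh(r_t(q)/2)$. The curvature tensor is bounded, so the holonomy differs from the identity by at most $C$ times this area \cite[\S6.2]{BK}. Thus $O_t(q)$ has a limit $O_\infty(q)$, and
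\begin{equation}\label{rot}
\|O_t(q)-O_\infty(q)\|\leq C\,r_t(q)\qquad\text{when }r_t(q)\leq1 .
\end{equation}
The maps $O_t(qq')$ and $O_t(q)O_t(q')$ differ by the holonomy of a triangle whose diameter tends to $0$. So $O_\infty$ is a homomorphism from $P$ to the orthogonal group.

\smallskip\noindent{\it Step 2: the choice of $q$.} Fix $p_0\neq1$ in $P$. The orthogonal group is covered by $C\e^{-N^2}$ sets of diameter $\e$. By the pigeonhole principle, at least $c\,\e^{N^2}n$ of the powers $1,p_0,\dots,p_0^n$ satisfy $\|O_\infty-I\|\leq\e$. They have length at most $|p_0|+2\log n$, by (\ref{subadd}). On the other hand, at most $\e^{-C}$ elements of $\Gamma$ have length less than $5\log\frac1\e$. Taking for $n$ a large fixed power of $1/\e$, we obtain $q\in P$ with
$$
\|O_\infty(q)-I\|\leq\e,\qquad 5\log\tfrac1\e\leq|q|\leq C\log\tfrac1\e .
$$
Let $t$ be such that $r_t(q)=\e$, and put $x=x_t$. By (\ref{compare}),
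\begin{equation}\label{height}
\tfrac2B\log\tfrac1\e-C\ \leq\ 2t-|q|\ \leq\ 2\log\tfrac1\e .
\end{equation}
By (\ref{rot}), the differential of $q$ at $x$ is within $C\e$ of parallel transport along $[x,qx]$. Since $q\exp_x=\exp_{qx}\circ\,dq$, the bounds on Jacobi fields give, for every $r>0$, a constant $K_r\geq1$ independent of $\e$ such that
\begin{equation}\label{displ}
d(y,qy)\leq K_r\e\qquad\text{whenever }d(x,y)\leq r .
\end{equation}

\smallskip\noindent{\it Step 3: the powers of $q$ escape at linear speed.} Consider the broken geodesic through $x,qx,q^2x,\dots$ Let $y$ be the point at distance $1$ from $x$ on the ray through $qx$. At each vertex, the path turns by the angle under which $y$ and $qy$ are seen from $qx$. By (\ref{displ}) and comparison with the plane, this angle is at most $2K_1\e$. The function $d(x,\cdot)$ is convex, so the angle between its gradient and the path does not increase along a side. This angle therefore stays below $1$ along the first $n:=\lfloor1/(2K_1\e)\rfloor$ sides, and
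$$d(x,q^nx)\geq n\e\cos1\geq c.$$
By (\ref{compare}), $|q^n|\geq2t-C_0$ for a constant $C_0$. We set $R=2t-C_0-4$. By (\ref{height}), $R$ lies in the required range, and $R-|q|\to+\infty$ as $\e\to0$. For $0\leq i\leq n$ we also have $|q^i|\leq2t+i\e\leq R+C$. So (\ref{subadd}) gives
\begin{equation}\label{escape}
|pq^n|\geq R+1\quad\text{and}\quad|pq^i|\leq R+C\qquad(|p|\leq R,\ 0\leq i\leq n).
\end{equation}

\smallskip\noindent{\it Step 4: averaging.} Suppose that $p\in P$ and $|pq|>R$. Then $|p|\geq R-2$ by (\ref{subadd}), so $(p^{-1}\bo|\xi)\geq t-C$. Hence $[p^{-1}\bo,\bo]$ contains a point $y$ within a fixed distance $r$ of $x$, and
\begin{equation}\label{step}
|pq|=d(p^{-1}\bo,q\bo)\leq d(p^{-1}\bo,y)+d(y,qy)+d(qy,q\bo)\leq|p|+K_r\e .
\end{equation}
Therefore $\ell(p):=\max(|p|,R)$ satisfies $\ell(pq)-\ell(p)\leq K_r\e$ for all $p\in P$.

We conclude as in the isoperimetric inequality of \cite{CS}. If $|p|\leq R$, the increments $\ell(pq^{i+1})-\ell(pq^i)$, $0\leq i<n$, have sum at least $1$ by (\ref{escape}). Since $n\leq1/\e$, at least $1/(2K_r\e)$ of them are $\geq\e/2$. So, for some $i$, the increment of index $i$ is $\geq\e/2$ for at least $N_P(R)/(2K_r)$ values of $p$. The corresponding elements $p'=pq^i$ satisfy $|p'q|>R$ and $|p'q|-|p'|\geq\e/2$. The remaining inequalities follow from (\ref{escape}) and (\ref{step}).
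\end{proof}

\section{Ruelle operators for geometrically finite groups}

\subsection{Coding by a partition of unity}

We use the following standard consequences of geometrical finiteness \cite{Bow}.
\begin{itemize}
\item Every point of $\Lambda$ is conical or lies in one of the orbits $\Gamma\xi_j$.
\item There is $\rho_0$ such that every conical point lies in $gU_{\rho_0}(g)$ for infinitely many $g\in\Gamma$.
\item The orbit $\Gamma\bo$ avoids a horoball centered at $\xi_j$, and $P_j$ acts properly and cocompactly on $Z\setminus\{\xi_j\}$.
\end{itemize}
The next lemma replaces the ping-pong structure of a Schottky group.

\begin{lemma}\label{coding}
There exist $\rho>0$, a countable alphabet $\cA$, elements $g_\alpha\in\Gamma$ and uniformly Lipschitz functions $w_\alpha:Z\to[0,1]$, $\alpha\in\cA$, with the following properties.
\begin{enumerate}
\item[(a)] Each $w_\alpha$ vanishes outside $U_\rho(g_\alpha)$, and $|g_\alpha|\geq L$, where $L\geq2\rho+3$ and
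$$e^{(2\delta+2)\rho}\sum_{|g|\geq L}e^{-(\delta+\frac12)|g|}\leq\tfrac12 .$$
\item[(b)] The function $w_*(z):=1-\sum_\alpha w_\alpha(g_\alpha^{-1}z)$ is non-negative and vanishes outside a finite set.
\item[(c)] Up to finitely many letters, $\cA$ is a finite union of families. A family $i$ is attached to a cusp $j=j(i)$, and every cusp has a family. Its letters are the pairs $(i,p)$, with $p$ in a cofinite subset of $P_j$, and $g_{(i,p)}=a_ipa_i'$ for some fixed $a_i,a_i'\in\Gamma$. There are $w_i\in\Lip$, not identically zero on $\Lambda$ and with the same zeros as each $w_{(i,p)}$, and a Lipschitz function $b_i$ on $\{w_i>0\}$, such that on this set
$$\frac{w_{(i,p)}}{w_i}-1\qquad\text{and}\qquad b(g_{(i,p)},\cdot)-|p|-b_i$$
have Lipschitz norm $O(e^{-|p|/2})$, and $D(g_{(i,p)}z,a_i\xi_j)=O(e^{-|p|/2})$.
\item[(d)] For every conical point $\eta$, every $z_0\in Z$ and every $n\geq1$, there are letters $\alpha_1,\dots,\alpha_n$ such that the points $z_l=g_{\alpha_l}z_{l-1}$ satisfy $w_{\alpha_l}(z_{l-1})>0$ and $D(z_n,\eta)\leq2^{-n}$.
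\end{enumerate}
\end{lemma}

\begin{proof}
{\it The constants.} For each $j$ choose a Lipschitz function $\chi_j\geq0$, with compact support in $Z\setminus\{\xi_j\}$, such that $\sum_{p\in P_j}\chi_j\circ p^{-1}=1$ on $Z\setminus\{\xi_j\}$. For $g\in\Gamma$ let
$$\chi_g(z)=\min\bigl(1,(\rho_0+2-(g^{-1}\bo|z))_+\bigr).$$
There is $r_0\in(0,1)$ such that $\chi_g>0$ on the $r_0$-neighbourhood of $U_{\rho_0+1}(g)$ for all $g$, and such that every $P_j$-orbit in $Z\setminus\{\xi_j\}$ contains the center of an $r_0$-ball on which $\chi_j>0$.

Every $\Gamma$-orbit in $Z$ accumulates on the whole of $\Lambda$. By compactness there is a finite set $F\subset\Gamma$, containing $1$, such that for every $z\in Z$ the set $Fz$ meets every $r_0$-ball centered on $\Lambda$. Choose $\rho_1\geq\rho_0+2$ such that $(\xi_j|\cdot)\leq\rho_1-1$ on the support of $\chi_j$. Put $\rho=\rho_1+\max_F|a'|$, choose $L$ as in (a), and let $L'=L+\max_F|a'|$.

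\smallskip\noindent{\it A finite cover.} To a conical point $\eta$ we attach one pair $(g,\chi_g)$, with $|g|\geq L'$ and $\eta\in gU_{\rho_0}(g)$, and the neighbourhood $gU_{\rho_0+1}(g)$ of $\eta$.

Consider now a parabolic point $a\xi_j$. Since $(ap)^{-1}\bo\to\xi_j$, all $p\in P_j$ outside a finite set $E$ satisfy $|ap|\geq L'$ and ${\rm supp}\,\chi_j\subset U_{\rho_1}(ap)$. We attach to $a\xi_j$ the pairs $(ap,\chi_j)$, $p\notin E$, and the neighbourhood $Z\setminus aE\,{\rm supp}\,\chi_j$. Away from $a\xi_j$, the sum $\sum_{p\notin E}\chi_j\circ(ap)^{-1}$ equals the Lipschitz function $1-\sum_{p\in E}\chi_j\circ(ap)^{-1}$.

Cover $\Lambda$ by the interiors of finitely many of these neighbourhoods, including those of $\xi_1,\dots,\xi_k$. Only finitely many points of $Z$ are left uncovered. Let $W$ be the sum of the functions $\chi\circ g^{-1}$ over the corresponding pairs $(g,\chi)$, each parabolic sum being extended by continuity. Then $W$ is Lipschitz, and $W\geq1$ on the covered set. The letters are the triples $\alpha=(g,\chi,a')$ with $a'\in F$, and we set
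$$
g_\alpha=ga',\qquad w_\alpha(z)=\frac{\chi(a'z)}{\#F\cdot\max(1,W(g_\alpha z))}.
$$
Properties (a) and (b) hold by construction. The $w_\alpha$ are uniformly Lipschitz by Fact \ref{shadow}.

\smallskip\noindent{\it Proof of (c).} A family $i$ is given by one of the selected points $a\xi_j$ and an element $a'\in F$. Write $z'=a'z$ and put
$$w_i(z)=\frac{\chi_j(z')}{\#F\cdot W(a\xi_j)},\qquad b_i(z)=b(a,\xi_j)-2(\xi_j|z')+b(a',z).$$
On the support of $\chi_j$, the map $p$ is $O(e^{-|p|})$-Lipschitz, and $D(pz',\xi_j)\leq D(pz',p\bo)+e^{-|p|/2}=O(e^{-|p|/2})$. By (\ref{ptolemy}), the function $D(p^{-1}\bo,\cdot)/D(\xi_j,\cdot)-1$ has Lipschitz norm $O(e^{-|p|/2})$ there. The estimates follow, because
$$b(apa',z)=b(a,pz')+|p|-2(p^{-1}\bo|z')+b(a',z).$$

\smallskip\noindent{\it Proof of (d).} Starting from $\eta_0=\eta$, choose successively pairs $(g_l,\chi^{(l)})$ such that $\chi^{(l)}>0$ on the $r_0$-ball centered at $\eta_l:=g_l^{-1}\eta_{l-1}$. On this ball $g_l$ is $\frac12$-Lipschitz. Choose $a'\in F$ with $D(a'z_0,\eta_n)<r_0$. The letters $(g_n,\chi^{(n)},a')$, $(g_{n-1},\chi^{(n-1)},1),\dots,(g_1,\chi^{(1)},1)$, in this order, have the required property.
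\end{proof}

\subsection{On the spectrum at the critical exponent}

{\bf Until \S\ref{complement} we assume that $m$ is finite.} Then (\ref{DOP}) holds, $m$ is ergodic, and $\sigma$ has no atom and has support $\Lambda$ \cite{DOP,Ro}. For $\Re s\geq\delta$ we define the {\it Ruelle operator} on $\Lip$ by
$$
\cL_s=\sum_{\alpha\in\cA}\cL_{\alpha,s},\qquad \cL_{\alpha,s}\varphi(z)=w_\alpha(z)\,e^{-sb(g_\alpha,z)}\varphi(g_\alpha z).
$$
Note that $b(g_\alpha,\cdot)\geq1$ wherever $w_\alpha>0$, and that $\sum_\alpha|g_\alpha|e^{-\delta|g_\alpha|}<+\infty$. By Fact \ref{shadow},
$$
\frac{|\cL_{\alpha,s}\varphi(z)-\cL_{\alpha,s}\varphi(z')|}{D(z,z')}\leq w_\alpha(z)\,e^{(2\delta+2)\rho-(\delta+1)|g_\alpha|}[\varphi]+C\br s e^{-\delta|g_\alpha|}|\varphi|_\infty .
$$
(If $w_\alpha$ vanishes at $z$ or at $z'$, the second term is enough.) By (b), $\sum_{g_\alpha=g}w_\alpha\leq1$ for each $g\in\Gamma$. So (a) gives
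\begin{equation}\label{LY}
[\cL_s\varphi]\leq\tfrac12[\varphi]+C\br s\,|\varphi|_\infty .
\end{equation}
By Hennion's theorem \cite{He}, the essential spectral radius of $\cL_s$ is at most $\frac12$. In particular $I-\cL_s$ is invertible as soon as it is injective.

Deep excursions in a cusp act almost as operators of rank one. Indeed, by (c), we have in operator norm and locally uniformly in $s\in\C$
\begin{equation}\label{rankone}
\cL_{(i,p),s}=e^{-s|p|}\bigl(\cR_{i,s}+O(e^{-|p|/2})\bigr),\qquad \cR_{i,s}\varphi:=\varphi(a_i\xi_{j(i)})\,w_i\,e^{-sb_i}.
\end{equation}
Let $\Pi_j(s)=\sum_{p\in P_j}e^{-s|p|}$. Summing over $p$, we obtain
\begin{equation}\label{affine}
\cL_s=\cL^0_s+\sum_{j=1}^k\Pi_j(s)\,\cL_s^j,\qquad\cL^j_s=\sum_{j(i)=j}\cR_{i,s},
\end{equation}
where $\cL^0_s,\dots,\cL^k_s$ are holomorphic on the larger half-plane $\Re s>\delta-\frac12$.

\begin{proposition}\label{gap}
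There are a positive function $h\in\Lip$, with $\cL_\delta h=h$ and $\sigma(h)=1$, and a number $\theta<1$, such that $\|\cL_\delta^n\varphi-\sigma(\varphi)h\|\leq C\theta^n\|\varphi\|$ for all $\varphi\in\Lip$.
\end{proposition}

\begin{proof}
By conformality and (b), $\sigma(\cL_\delta\varphi)=\sigma((1-w_*)\varphi)=\sigma(\varphi)$. So the spectral radius $r$ of $\cL_\delta$ is at least $1$, and exceeds the essential one. By the Krein--Rutman theorem in the form of \cite{Nu}, $\cL_\delta h=rh$ for some non-zero $h\geq0$.

Suppose that $h$ vanishes on $\Lambda$. For a suitable fixed $\rho'$, every set $U_{\rho'}(\gamma)$ meets $\Lambda$, so $\gamma\bo$ is within $Ce^{-|\gamma|}$ of $\Lambda$. Hence $J=\sup_\gamma e^{|\gamma|}h(\gamma\bo)$ is finite. By (a),
$$rJ\leq J\,\sup_z\sum_\alpha w_\alpha(z)e^{-(\delta+1)b(g_\alpha,z)}\leq J/2,$$
so $h=0$, a contradiction. Thus $h$ is positive near some conical point, and (d) shows that it is positive everywhere. Integrating against $\sigma$ gives $r=1$.

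The operator $Qu=\cL_\delta(hu)/h$ is Markov, so it has no Jordan block on the unit circle. Let $Qu=\lambda u$ with $|\lambda|=1$ and $u\neq0$, and let $|u|$ be maximal at $z_0$. By convexity, $u(z_n)=\lambda^nu(z_0)$ for every sequence as in (d). Hence $\lambda^nu(z_0)\to u(\eta)$ for every conical point $\eta$. So $\lambda=1$, and $u$ is equal on $\Lambda$ to a constant of modulus $|u|_\infty$. Applying this to $u-u(z_0)$, we see that $u$ is constant. The proposition now follows from quasi-compactness.
\end{proof}

\subsection{The mass of the cusps}

We introduce the positive numbers
$$
\mu=\sum_\alpha\int b(g_\alpha,\cdot)\,\cL_{\alpha,\delta}h\,d\sigma,\qquad c_j=\sigma(\cL^j_\delta h),
$$
and, for $t\geq0$, the non-increasing functions
$$
T_j(t)=\sum_{p\in P_j,\ |p|>t}e^{-\delta|p|},\qquad T=\frac1\mu\sum_jc_jT_j,\qquad H(t)=\int_t^{\infty}T=\frac1\mu\sum_jc_j\sum_{p\in P_j}(|p|-t)_+e^{-\delta|p|}.
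$$

\begin{lemma}\label{mass}
For large $t$ one has $H(t+C)-Ce^{-t/2}\leq\tau(t)\leq H(t-C)+Ce^{-t/2}$. Consequently the conditions $\tau(t)=O(t^{-\beta})$, $H(t)=O(t^{-\beta})$ and $T(t)=O(t^{-\beta-1})$ are equivalent, and they imply $\tau(t)=H(t)+O(t^{-\beta-1})$.
\end{lemma}

\begin{proof}
We compute in two ways the proportion of time that a typical ray spends at distance more than $t/2$ from $\Gamma\bo$. Pick $z_0$ with law $h\sigma$. By the ergodicity and the product structure of $m$, the ray $[\bo,z_0)$ is almost surely asymptotic to a geodesic which is generic for $m$. So the upper and lower limits of this proportion lie between $\tau(t+1)$ and $\tau(t-1)$.

Now, given $z_{n-1}$, choose a letter $\alpha_n=\alpha$ with probability $w_\alpha(g_\alpha^{-1}z_{n-1})$, and set $z_n=g_{\alpha_n}^{-1}z_{n-1}$. By conformality this chain is stationary, and its time reversal has transition operator $Q$. It is ergodic by Proposition \ref{gap}. The letter $\alpha$ has probability $\sigma(\cL_{\alpha,\delta}h)$, and $b(g_{\alpha_n},z_n)$ has mean $\mu$. By (\ref{rankone}), for a given $p\in P_j$ of large length, the letters $(i,p)$ with $j(i)=j$ have total probability $c_je^{-\delta|p|}(1+O(e^{-|p|/2}))$.

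Let $x_n=g_{\alpha_1}\cdots g_{\alpha_n}\bo$. We have $(x_{n-1}|z_0)_{x_n}\leq\rho$ and $d(x_{n-1},x_n)\geq2\rho+3$, where the subscript is the base point. We claim that $(\bo|z_0)_{x_n}\leq\rho+1$. If this holds for $n-1$, the triangle inequality for $D$ based at $x_{n-1}$ gives $(\bo|x_n)_{x_{n-1}}\leq\rho+2$. Then $(\bo|x_{n-1})_{x_n}\geq\rho+1$, and the triangle inequality based at $x_n$ gives the claim for $n$. So $x_n$ is at bounded distance from the point of $[\bo,z_0)$ with parameter $t_n=\sum_{l\leq n}b(g_{\alpha_l},z_l)$. Moreover $t_n/n\to\mu$ almost surely.

If $\alpha_n=(i,p)$, the part of the ray between $t_{n-1}$ and $t_n$ is at bounded distance from a translate of $[\bo,p\bo]$. Since $\Gamma\bo$ avoids a horoball centered at $\xi_j$, the point of $[\bo,p\bo]$ with parameter $u$ is at distance $\min(u,|p|-u)+O(1)$ from $\Gamma\bo$. So this part of the ray contributes a time between $(|p|-t-C)_+$ and $(|p|-t+C)_+$. The finitely many other letters contribute nothing when $t$ is large. The ergodic theorem for the chain gives the first assertion. The others follow from it and from $tT(2t)\leq H(t)$.
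\end{proof}

\subsection{The resolvent on the critical line}

At frequency $y\in\R$ we use the norm $\|\varphi\|_y=|\varphi|_\infty+[\varphi]/\br y$, as in \cite{D1,D2}.

\begin{proposition}\label{resolvent}
Let $y_0>0$. There are $A,C>0$ such that, for $|y|\geq y_0$, the operator $I-\cL_{\delta+iy}$ is invertible and $\|(I-\cL_{\delta+iy})^{-1}\|_y\leq C\br y^A$. If some cusp is fully dominant, $A$ can be taken arbitrarily small.
\end{proposition}

\begin{proof}
Suppose that $\|(I-\cL_{\delta+iy})\varphi\|_y\leq\omega\|\varphi\|_y$, with $\varphi\neq0$ and $0<\omega\leq\frac14$. It is enough to prove that $\omega\geq c\br y^{-A}$.

By (\ref{LY}), $[\varphi]\leq C\br y|\varphi|_\infty$. Scale $\varphi$ so that $u=\varphi/h$ satisfies $|u|_\infty=1$, and set $q_\alpha=\cL_{\alpha,\delta}h/h$. Then $\sum_\alpha q_\alpha=1$ and
\begin{equation}\label{approx}
[u]\leq C\br y,\qquad\Bigl|u(z)-\sum_\alpha q_\alpha(z)e^{-iyb(g_\alpha,z)}u(g_\alpha z)\Bigr|\leq C\omega\qquad(z\in Z).
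\end{equation}
The function $v=1-|u|$ vanishes at some point $z_0$ and satisfies $Qv\leq v+C\omega$. So $Q^nv(z_0)\leq Cn\omega$, and Proposition \ref{gap} gives $\sigma(hv)\leq Cn\omega+C\theta^n\br y$ for all $n$. Hence
$$\sigma(hv)\leq C\omega',\qquad\text{where }\omega':=\omega\log(\br y/\omega).$$
Fix a cusp $j$, fully dominant if there is one, and a family $i$ attached to it. Since $\sigma(w_i)>0$, there is a point $z$ with $w_i(z)\geq c$ and $v(z)\leq C\omega'$. Expanding the squares and using (\ref{approx}), we get
\begin{equation}\label{variance}
\sum_\alpha q_\alpha(z)\,\bigl|u(z)-e^{-iyb(g_\alpha,z)}u(g_\alpha z)\bigr|^2\leq1-|u(z)|^2+C\omega\leq C\omega'.
\end{equation}

Apply Proposition \ref{spread} to $P_j$ with $\e=\e_1/\br y$, where $\e_1$ is a small constant. Let $p$ be one of the elements it provides. For $p'\in\{p,pq\}$ we have $e^{-|p'|/2}\leq\e^2$. So, by (c) and (\ref{approx}), the letter $\alpha=(i,p')$ satisfies
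$$
q_\alpha(z)\geq ce^{-\delta R},\qquad e^{-iyb(g_\alpha,z)}u(g_\alpha z)=e^{-iy|p'|}u_*+O(\e_1^2),
$$
where $u_*=e^{-iyb_i(z)}u(a_i\xi_j)$ does not depend on $p'$. On the other hand, $|y|(|pq|-|p|)$ lies in $[c\e_1,C\e_1]$. If $|u(z)|\geq\frac12$, it follows that
$$|u(z)e^{iy|p|}-u_*|+|u(z)e^{iy|pq|}-u_*|\geq c\e_1 .$$
We fix $\e_1$ small enough for this to dominate the error $O(\e_1^2)$. Then one of the two letters contributes at least $ce^{-\delta R}$ to (\ref{variance}). Each letter occurs for at most two values of $p$, so
$$
N_{P_j}(R)\,e^{-\delta R}\leq C\omega',\qquad\text{with }R\leq C\log(2\br y).
$$
This also holds if $|u(z)|<\frac12$, since then $\omega'\geq c$ and the left-hand side is bounded.

The left-hand side is always at least $c\br y^{-C}$. If the cusp is fully dominant, it is at least $c_\kappa\br y^{-\kappa}$ for every $\kappa>0$. Since $\omega'\leq C_\kappa\,\omega^{1-\kappa}\br y^\kappa$, the proposition follows.
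\end{proof}

\section{Second order asymptotics}

\subsection{The Poincar\'e series near the critical exponent}

For $\varphi,\psi\in\Lip$ and $\Re s>\delta$ we set
$$\bP_s(\varphi,\psi)=\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\varphi(\gamma\bo)\,\psi(\gamma^{-1}\bo).$$
Insert the identity $1=w_*(\gamma\bo)+\sum_\alpha w_\alpha(g_\alpha^{-1}\gamma\bo)$ into $\bP_s(u,\psi)$, and subtract $\bP_s(\cL_su,\psi)$. We find $\bP_s((I-\cL_s)u,\psi)=\Psi_s(u,\psi)$, where
$$
\Psi_s(u,\psi)=\bP_s(w_*u,\psi)+\sum_{\gamma,\alpha}e^{-s|\gamma|}\,\cL_{\alpha,s}u(\gamma\bo)\,\Delta_{\gamma,\alpha},\qquad
\Delta_{\gamma,\alpha}=\psi(\gamma^{-1}g_\alpha^{-1}\bo)-\psi(\gamma^{-1}\bo).
$$
The first term is a finite sum. For $\Re s>\delta$ the operator $I-\cL_s$ is invertible, because $|\cL_s^n\varphi|\leq e^{-n(\Re s-\delta)}\cL_\delta^n|\varphi|$. Therefore
\begin{equation}\label{poincare}
\bP_s(\varphi,\psi)=\Psi_s\bigl((I-\cL_s)^{-1}\varphi,\psi\bigr).
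\end{equation}

If $w_\alpha(\gamma\bo)>0$, then $g_\alpha^{-1}\bo\in U_\rho(\gamma^{-1})$, and Fact \ref{shadow} gives
\begin{equation}\label{Delta}
|\Delta_{\gamma,\alpha}|\leq\min\bigl(2|\psi|_\infty,\ e^{\rho-|\gamma|}[\psi]\bigr).
\end{equation}
For $\alpha=(i,p)$, the point $g_\alpha^{-1}\bo$ is within $O(e^{-|p|/2})$ of $(a_i')^{-1}\xi_j$. By the same Fact, $\Delta_{\gamma,\alpha}$ is within $O(e^{-|\gamma|-|p|/2}[\psi])$ of a quantity independent of $p$. With (\ref{rankone}), this gives the analogue of (\ref{affine}):
\begin{equation}\label{affine2}
\Psi_s=\Psi_s^0+\sum_j\Pi_j(s)\Psi^j_s,
\end{equation}
where the bounded bilinear forms $\Psi^0_s,\dots,\Psi_s^k$ are holomorphic on $\Re s>\delta-\frac12$.

For $\Re\zeta\geq0$ put ${\bf T}(\zeta)=(\widehat T_1(\zeta),\dots,\widehat T_k(\zeta))$ and
$$V(\zeta)=\widehat T(0)-\widehat T(\zeta)=\int_0^\infty(1-e^{-\zeta t})T(t)\,dt .$$
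These functions are continuous by (\ref{DOP}), and $V(\zeta)=\zeta\widehat H(\zeta)$ when $\Re\zeta>0$.

\begin{lemma}\label{local}
There are a bounded bilinear form $\cB$ on $\Lip$, and a map $\Phi$ with values in such forms, holomorphic near $(0,{\bf T}(0))\in\C^{1+k}$, such that for all small $\zeta$ with $\Re\zeta>0$
$$
\bP_{\delta+\zeta}=\frac{\cB}{\zeta\,(1-V(\zeta))}+\Phi(\zeta,{\bf T}(\zeta)).
$$
\end{lemma}

\begin{proof}
In (\ref{affine}) and (\ref{affine2}) take $s=\delta+\zeta$, and replace $\Pi_j(s)$ by $\Pi_j(\delta)+x_j$, where $x\in\C^k$ is a new variable. We obtain families $\cL(\zeta,x)$ and $\Psi(\zeta,x)$, holomorphic near $0$. The original ones correspond to $x=-\zeta{\bf T}(\zeta)$.

By Proposition \ref{gap} and analytic perturbation theory, $\cL(\zeta,x)$ has a simple eigenvalue $\lambda(\zeta,x)$ close to $1$, and $(1-\lambda)(I-\cL)^{-1}$ extends holomorphically near $0$. Moreover $d\lambda=\sigma(d\cL\,h)$ at $0$. By (\ref{poincare}) there is a holomorphic $G$ such that $\zeta\bP_{\delta+\zeta}=E(\zeta,{\bf T}(\zeta))$, where
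$$
E(\zeta,v)=\frac{G(\zeta,-\zeta v)}{\Theta(\zeta,v)},\qquad\Theta(\zeta,v)=\frac{1-\lambda(\zeta,-\zeta v)}\zeta .
$$
The function $\Theta$ is holomorphic near $(0,{\bf T}(0))$, and $\Theta(0,\cdot)$ is affine with coefficients $\partial_{x_j}\lambda(0)=c_j$. Its value at ${\bf T}(0)$ is $-\sigma(\cL'_\delta h)=\mu$, where $\cL'_\delta$ is the right derivative of $\cL_s$ at $\delta$. So $E$ is holomorphic near $(0,{\bf T}(0))$, and $\Theta(0,{\bf T}(\zeta))=\mu(1-V(\zeta))$. We take $\cB=G(0,0)/\mu$ and $\Phi(\zeta,v)=(E(\zeta,v)-E(0,v))/\zeta$.
\end{proof}

\subsection{A renewal theorem}

We first recall a local and weighted form of the Wiener--L\'evy theorem.

\begin{fact}\label{wiener}
Let $u_0,\dots,u_k$ be $O(\br t^{-\nu})$ on $\R$, with $\nu>1$, and let $r>0$. Let $\chi\in C_c^\infty(\R)$ be supported close enough to $0$. Then, for every $\Phi$ holomorphic and bounded on the polydisc of radius $r$ centered at $(\widehat u_j(0))_j$, the function $\chi(y)\,\Phi((\widehat u_j(iy))_j)$ is the Fourier transform of a function which is $O(|\Phi|_\infty\br t^{-\nu})$.
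\end{fact}

\begin{proof}
Let $\vartheta$ be a Schwartz function whose Fourier transform is $1$ near $0$, and let $\vartheta_\e(t)=\e\vartheta(\e t)$. The functions $v_j=u_j*\vartheta_\e-\widehat u_j(0)\vartheta_\e$ tend to $0$ in $L^1$ with $\e$. Fix $\e$ so that their norms are at most $r/2$. They are $O(\br t^{-\nu})$, and $\widehat v_j=\widehat u_j-\widehat u_j(0)$ near $0$ on the imaginary axis. In a convolution of $n$ of them evaluated at $t$, some variable has modulus at least $|t|/n$. So this convolution is $O(n^{\nu+1}(r/2)^n\br t^{-\nu})$. It remains to substitute the $v_j$ into the Taylor series of $\Phi$.
\end{proof}

Let $S:\R\to\C$ be bounded, continuous and zero near $-\infty$. We call $S$ {\it admissible} if
$$\widehat S(\zeta)=\bP_{\delta+\zeta}(\varphi_\zeta,\psi_\zeta)\qquad(0<\Re\zeta<\delta/2),$$
where $\zeta\mapsto\varphi_\zeta$ and $\zeta\mapsto\psi_\zeta$ are holomorphic from the strip $|\Re\zeta|<\delta/2$ to $\Lip$. For $n\in\Z$ we then set $M_n=\sup\|\varphi_\zeta\|_n\cdot\sup\|\psi_\zeta\|_n$, the suprema being taken over the part $|\Im\zeta-n|\leq2$ of the strip.

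\begin{proposition}\label{renewal}
Assume that $H(t)=O(t^{-\beta})$, and let $\beta'<\beta+1$. There is $A>0$ such that, for every admissible $S$ and every $t\geq1$,
$$
S(t)=\cB(\varphi_0,\psi_0)\bigl(1+H(t)+O(t^{-2\beta})\bigr)+O\Bigl(t^{-\beta'}\sum_{n\in\Z}\br n^AM_n\Bigr),
$$
with constants independent of $S$. If some cusp is fully dominant, $A$ can be taken arbitrarily small.
\end{proposition}

\begin{proof}
We may assume that $\beta'>1$ is not an integer and that the sum is finite. Each $T_j$ is $O(\br t^{-\beta-1})$. Take a smooth partition of unity $1=\chi_*+\sum_{n\in\Z}\chi_n$ on $\R$. Here $\chi_*$ equals $1$ near $0$ and has small support, while the $\chi_n$ are supported in $[n-1,n+1]$ and have derivatives bounded uniformly in $n$. It gives a decomposition $S=S_*+\sum_nS_n$ of tempered distributions. The Fourier transform of $S$ is the limit of $y\mapsto\widehat S(x+iy)$ as $x\downarrow0$.

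\smallskip\noindent{\it High frequencies.} We work on the support of $\chi_n$, with the norm $\|\cdot\|_n$. By Fact \ref{shadow}, each derivative in $y$ of $e^{iy|g_\alpha|}\cL_{\alpha,\delta+iy}$ is $O(e^{-\delta|g_\alpha|})$, uniformly in $n$. Since $\sum_\alpha|g_\alpha|^{\beta'}e^{-\delta|g_\alpha|}<+\infty$, the map $y\mapsto\cL_{\delta+iy}$ is bounded in $C^{\beta'}$. By Proposition \ref{resolvent} and the resolvent identity, $(I-\cL_{\delta+iy})^{-1}$ has $C^{\beta'}$ norm $O(\br n^{(\beta'+2)A_0})$, where $A_0$ is the exponent of that proposition.

By (\ref{Delta}), $|\Delta_{\gamma,\alpha}|\leq C\|\psi\|_n\br n^\kappa e^{-\kappa|\gamma|}$ for any $\kappa\in(0,1]$. So $y\mapsto\Psi_{\delta+iy}$ has $C^{\beta'}$ norm $O(\br n^\kappa)$. The derivatives of $\varphi_\zeta$ and $\psi_\zeta$ are bounded by Cauchy's formula. By (\ref{poincare}), the Fourier transform of $S_n$ has $C^{\beta'}$ norm $O(\br n^AM_n)$, with $A=(\beta'+2)A_0+\kappa$. Hence
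$$S_n(t)=O(\br t^{-\beta'}\br n^AM_n).$$
In particular $\sum S_n$ converges uniformly, and the decomposition of $S$ holds pointwise.

\smallskip\noindent{\it Low frequencies.} By Lemma \ref{local}, for small $\zeta$ with $\Re\zeta>0$,
\begin{equation}\label{low}
\widehat S(\zeta)=\cB(\varphi_0,\psi_0)\Bigl(\frac1\zeta+\widehat H(\zeta)+\frac{\widehat H(\zeta)V(\zeta)}{1-V(\zeta)}\Bigr)+\Phi_1(\zeta,{\bf T}(\zeta)),
\end{equation}
where $\Phi_1$ is holomorphic and $O(M_0)$ on a fixed polydisc. We apply Fact \ref{wiener} to the $T_j$ and to a Schwartz function $u_0$ with $\widehat u_0(iy)=iy$ near $0$. It shows that the last term contributes $O(M_0t^{-\beta-1})$ to $S_*(t)$.

Multiplying by $\chi_*$ amounts to convolving with a Schwartz function of integral $1$. Since $H'=-T$, the terms $1/\zeta$ and $\widehat H$ contribute $1+H(t)+O(t^{-\beta-1})$.

Next, $\widehat HV=\widehat K$, where
$$K(t)=H(0)H(t)-H*T(t)=H(t)^2-\int_0^t\bigl(H(t-u)-H(t)\bigr)T(u)\,du .$$
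Splitting the integral at $t/2$ and using $\int_0^tuT(u)du\leq\int_0^tH$, we find
$$|K(t)|\leq H(t)^2+2\,T(t/2)\int_0^tH=O(\br t^{-\beta''}),\qquad\beta'':=\min(2\beta,\beta').$$
By Fact \ref{wiener}, $\chi_*(y)/(1-V(iy))$ is the Fourier transform of a function $J=O(\br t^{-\beta-1})$. Since $V(\zeta)=O(|\zeta|^{\min(\beta,1/2)})$, the function $\widehat K=V^2/\zeta$ is dominated near $0$ by an integrable function of $\Im\zeta$. We can therefore let $\Re\zeta$ tend to $0$, and the third term of (\ref{low}) contributes $K*J$. Splitting this convolution at $t/2$ shows that it is $O(t^{-\beta''})$. Since $\cB(\varphi_0,\psi_0)=O(M_0)$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

{\it Correlations as orbital sums.} Write $f_1$, and the function $v\mapsto f_2(-v)$, as the sums of the $\Gamma$-translates of functions $\tilde f_1,\tilde f_2\in C_c^\infty(T^1X)$. For $\xi\in\Lambda$ and $z\in Z\setminus\{\xi\}$, let $u\mapsto v(\xi,z,u)$ be the tangent vector of the complete geodesic from $\xi$ through $z$. It is parametrized so that the point $u=0$ lies on the horosphere centered at $\xi$ through $\bo$. From the definitions,
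$$
-\gamma^{-1}\phi_tv(\xi,\gamma\eta,u)=v(\eta,\gamma^{-1}\xi,\ell-t-u),\qquad \ell:=|\gamma|-2(\gamma^{-1}\bo|\eta)-2(\xi|\gamma\eta).
$$
We unfold the integral, write the forward endpoint as $\gamma\eta$, and use conformality. This gives
$$
{\bf C}_t(f_1,f_2)=\iint\sum_\gamma e^{-\delta\ell}\int_\R\tilde f_1(v(\xi,\gamma\eta,u))\,\tilde f_2(v(\eta,\gamma^{-1}\xi,\ell-t-u))\,du\ d\sigma(\xi)\,d\sigma(\eta).
$$
In a non-zero term, the geodesic $(\xi,\gamma\eta)$ passes near $\bo$ and, a time $t$ later, near $\gamma\bo$. So $|\gamma|=t+O(1)$, and $(\xi|\gamma\bo)$ and $(\eta|\gamma^{-1}\bo)$ are bounded. We may therefore insert the factor $\chi((\xi|\gamma\bo))\,\chi((\eta|\gamma^{-1}\bo))$, where $\chi\in C_c^\infty(\R)$ equals $1$ on a large interval. For $l=1,2$ set
$$
F_{l,\xi}(z,u)=\chi((\xi|z))\,e^{2\delta(\xi|z)}\,\tilde f_l\bigl(v(\xi,z,u-2(\xi|z))\bigr).
$$
If $(\xi|z)$ is bounded and $D(z,z')$ is small, the geodesics from $\xi$ through $z$ and $z'$ are at bounded distance at time $(z|z')$. By (\ref{compare}) they are $O(D(z,z'))$-close at bounded times, and so are their tangent vectors. Hence $F_{l,\xi}$ and each of its derivatives in $u$ are bounded, Lipschitz in $z$, and supported in a bounded range of $u$, uniformly in $\xi$.

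Where the inserted factor is non-zero, Fact \ref{shadow} shows that $D(\gamma\eta,\gamma\bo)$ and $D(\gamma^{-1}\xi,\gamma^{-1}\bo)$ are $O(e^{-|\gamma|})$. We replace $\gamma\eta$ by $\gamma\bo$ and $\gamma^{-1}\xi$ by $\gamma^{-1}\bo$. By (\ref{roblin}) there are $O(e^{\delta t})$ terms, so
\begin{equation}\label{unfold}
{\bf C}_t(f_1,f_2)=\iint S_{\xi,\eta}(t)\,d\sigma(\xi)\,d\sigma(\eta)+O(e^{-t}),
\end{equation}
where
$$
S_{\xi,\eta}(t)=\sum_\gamma e^{-\delta|\gamma|}\int_\R F_{1,\xi}(\gamma\bo,u)\,F_{2,\eta}(\gamma^{-1}\bo,|\gamma|-t-u)\,du .
$$
This function is admissible, with $\varphi_\zeta=\int F_{1,\xi}(\cdot,u)e^{\zeta u}du$ and $\psi_\zeta=\int F_{2,\eta}(\cdot,u)e^{\zeta u}du$. Integration by parts shows that $M_n$ decays faster than any power of $|n|$, uniformly in $(\xi,\eta)$.

\medskip\noindent{\it Condition (i) implies (\ref{expansion}).} Apply Proposition \ref{renewal} in (\ref{unfold}), and replace $H$ by $\tau$ using Lemma \ref{mass}. We obtain (\ref{expansion}) with the constant $\overline\cB=\iint\cB(\varphi_0,\psi_0)\,d\sigma\,d\sigma$ in place of $m(f_1)m(f_2)$. The two constants agree by (\ref{mixing}). So (i) implies (ii), which clearly implies (iii). Under PGC the function $T$ decays exponentially, so (i) holds for every $\beta$.

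\medskip\noindent{\it Condition (iii) implies (i).} Let $\overline S$ be the double integral in (\ref{unfold}), and let $\beta_0=\min(\beta,\frac12)$. Lemma \ref{local} requires no hypothesis on $\tau$. Together with (iii) it gives, as $\zeta\downarrow0$ in $\R$,
$$
\frac{\overline\cB}{1-V(\zeta)}+O(\zeta)=\zeta\,\widehat{\overline S}(\zeta)=m(f_1)m(f_2)+O(\zeta^{\beta_0}).
$$
Hence $\overline\cB=m(f_1)m(f_2)\neq0$ and $V(\zeta)=O(\zeta^{\beta_0})$. Since $V(\zeta)\geq(1-e^{-1})H(1/\zeta)$, condition (i) holds with exponent $\beta_0$. Suppose that it holds with some exponent $\beta_1$. Comparing (\ref{expansion}) with (iii), we see that it holds with exponent $\min(\beta,2\beta_1,\beta_1+\frac12)$. After finitely many steps we reach $\beta$.\qed

\subsection{Proofs of Theorem \ref{thmB} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $f_1,f_2$ are only Lipschitz, (\ref{unfold}) remains valid. In that case $|\varphi_\zeta|_\infty=O(\br\zeta^{-1})$ and $[\varphi_\zeta]=O(1)$, and likewise for $\psi_\zeta$. So $M_n=O(\br n^{-2})$. With a fully dominant cusp we can take $A<1$ in Proposition \ref{renewal}, and (\ref{expansion}) follows.

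We turn to the orbital function. The function $b_x(z)=d(\bo,x)-2(x|z)$ is Lipschitz for $D$, and equals $d(x,z)-d(\bo,z)$ on $X$. Since $D(\gamma x',\gamma\bo)=O(e^{-|\gamma|})$, we have
$$d(x,\gamma x')=\ell(\gamma)+O(e^{-|\gamma|}),\qquad\ell(\gamma):=|\gamma|+b_x(\gamma\bo)+b_{x'}(\gamma^{-1}\bo).$$
Let $\vartheta$ be a smooth probability density supported in $[-1,1]$. For $0<\e\leq1$ set
$$S_\e(t)=e^{-\delta t}\int\#\{\gamma:\ell(\gamma)\leq t-\e u\}\,\vartheta(u)\,du .$$
If $R$ is large and $\e\geq e^{-R/2}$, then
$$e^{-2\delta\e}S_\e(R-2\e)\leq e^{-\delta R}N_\Gamma(x,x',R)\leq e^{2\delta\e}S_\e(R+2\e).$$
The function $S_\e$ is admissible, with $\varphi_\zeta=s^{-1}\widehat\vartheta(\e s)e^{-sb_x}$ and $\psi_\zeta=e^{-sb_{x'}}$, where $s=\delta+\zeta$. Here $M_n=O(\br n^{-1}\br{\e n}^{-A-1})$, so $\sum\br n^AM_n=O(\e^{-A})$. Also $\cB(\varphi_0,\psi_0)=c_*+O(\e)$, with $c_*$ independent of $\e$. Proposition \ref{renewal} and Lemma \ref{mass} give
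$$
e^{-\delta R}N_\Gamma(x,x',R)=c_*(1+\tau(R))+O\bigl(\e+R^{-2\beta}+\e^{-A}R^{-\beta'}\bigr).
$$
Taking $\e=R^{-\kappa}$ with $\kappa$ small proves the first assertion, and $c_*=c_{x,x'}$ by (\ref{roblin}). If a cusp is fully dominant, take $\e=R^{-\beta-1}$. Since $A$ is then arbitrarily small and $\beta'<\beta+1$ is arbitrary, we obtain (\ref{counting}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We take the construction of \cite[Theorem 1.1 and \S4]{P}, with the parameter called $\alpha$ there equal to $\beta+2$, and with a smooth cut-off in the definition of the metric. It gives a geometrically finite Schottky group with one cusp $\langle p\rangle$, with $\delta=\frac12$ and $m$ finite, such that
$$|p^n|=2\log|n|+2(\beta+2)\log\log|n|+O(1).$$
Our theorems are invariant under scaling of the metric, so they apply to it. The cusp is fully dominant. Since $e^{-\delta|p^n|}\asymp|n|^{-1}(\log|n|)^{-\beta-2}$, we have $T(t)\asymp t^{-\beta-1}$, and Lemma \ref{mass} gives $\tau(t)\asymp t^{-\beta}$. For $\beta'>\beta$, the error terms in (\ref{expansion}) and (\ref{counting}) are therefore $o(\tau)$.
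\end{proof}

\subsection{Complement}\label{complement}

In \cite{P}, the Poincar\'e series of a Schottky group is compared with the potential of a Ruelle operator up to bounded factors. Identity (\ref{poincare}) is an exact form of this comparison. Lemma \ref{coding} and the decompositions (\ref{affine}) and (\ref{affine2}) do not use the finiteness of $m$ when $\Re s>\delta$. They have the following consequence, which extends the classical formula for the growth series of a free product.

\begin{proposition}
Let $\Gamma$ be any geometrically finite group with cusps, convergent or divergent. For $\Re s>\delta$, its Poincar\'e series is a rational function of $\Pi_1(s),\dots,\Pi_k(s)$ whose coefficients are meromorphic on $\Re s>\delta-\frac12$.
\end{proposition}

\begin{proof}
Let $\Pi'_i(s)$ be the sum of $e^{-s|p|}$ over the letters $(i,p)$ with $|p|\geq|b_i|_\infty+1$. It differs from $\Pi_{j(i)}$ by an entire function. By (\ref{rankone}), the operator $\mathcal K_s=\cL_s-\sum_i\Pi_i'(s)\cR_{i,s}$ extends holomorphically to $\Re s>\delta-\frac12$. At each point of this half-plane, it is the sum of finitely many $\cL_{\alpha,s}$, of a combination of the $\cR_{i,s}$, and of an operator of norm at most $\frac14$. By the choice of $L$ in (a), the proof of (\ref{LY}) applies to the finite sum. So $\|\mathcal K_s\varphi\|\leq\frac34\|\varphi\|+C_s|\varphi|_\infty$.

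The inclusion of $\Lip$ in $C(Z)$ is compact. Hence $I-t\mathcal K_s$ is semi-Fredholm for $0\leq t\leq1$, and so it is Fredholm of index $0$. As $s\to+\infty$ in $\R$, both $\cL_s$ and $\Pi'_i(s)\cR_{i,s}$ tend to $0$. By the analytic Fredholm theorem, $(I-\mathcal K_s)^{-1}$ is meromorphic on the half-plane.

For large real $s$, the function $u=(I-\cL_s)^{-1}1$ satisfies
$$u=(I-\mathcal K_s)^{-1}\Bigl(1+\sum_i\Pi_i'(s)\,u(a_i\xi_{j(i)})\,w_ie^{-sb_i}\Bigr).$$
Evaluating at the points $a_i\xi_{j(i)}$ gives a finite linear system, whose determinant tends to $1$ as $s\to+\infty$. We solve it by Cramer's rule and substitute into $\bP_s(1,1)=\Psi_s(u,1)$, using (\ref{affine2}). The resulting identity extends to $\Re s>\delta$ by analytic continuation.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ba} M. Babillot, {\it On the mixing property for hyperbolic systems}, Israel J. Math. 129 (2002).

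\bibitem{Bow} B. H. Bowditch, {\it Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).

\bibitem{BK} P. Buser, H. Karcher, {\it Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem{CS} T. Coulhon, L. Saloff-Coste, {\it Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem{DOP} F. Dal'Bo, J.-P. Otal, M. Peign\'e, {\it S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).

\bibitem{DP} F. Dal'Bo, M. Peign\'e, {\it Some negatively curved manifolds with cusps, mixing and counting}, J. Reine Angew. Math. 497 (1998).

\bibitem{DPPS} F. Dal'Bo, M. Peign\'e, J.-C. Picaud, A. Sambusetti, {\it Convergence and counting in infinite measure}, arXiv:1503.03895.

\bibitem{D1} D. Dolgopyat, {\it On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).

\bibitem{D2} D. Dolgopyat, {\it Prevalence of rapid mixing in hyperbolic flows}, Ergodic Theory Dynam. Systems 18 (1998).

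\bibitem{Go} S. Gou\"ezel, {\it Sharp polynomial estimates for the decay of correlations}, Israel J. Math. 139 (2004).

\bibitem{HI} E. Heintze, H.-C. Im Hof, {\it Geometry of horospheres}, J. Differential Geom. 12 (1977).

\bibitem{He} H. Hennion, {\it Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{Kh} O. Khalil, {\it Exponential mixing via additive combinatorics}, preprint (2023).

\bibitem{La} S. Lalley, {\it Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits}, Acta Math. 163 (1989).

\bibitem{LP} J. Li, W. Pan, {\it Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps}, Invent. Math. 231 (2023).

\bibitem{LL} F. Liu, X. Liu, {\it Measures of maximal entropy for geodesic flows on noncompact manifolds of nonpositive curvature}, arXiv:2610.37439.

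\bibitem{MT} I. Melbourne, D. Terhesiu, {\it Operator renewal theory for continuous time dynamical systems with finite and infinite measure}, arXiv:1404.2508.

\bibitem{NS} B. Nica, J. \v Spakula, {\it Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).

\bibitem{Nu} R. D. Nussbaum, {\it Eigenvectors of nonlinear positive operators and the linear Krein--Rutman theorem}, in Fixed Point Theory, Lecture Notes in Math. 886 (1981).

\bibitem{OP} J.-P. Otal, M. Peign\'e, {\it Principe variationnel et groupes kleiniens}, Duke Math. J. 125 (2004).

\bibitem{P} M. Peign\'e, {\it On some exotic Schottky groups}, Discrete Contin. Dyn. Syst. 31 (2011).

\bibitem{PTV} M. Peign\'e, S. Tapie, P. Vidotto, {\it Counting for some convergent groups}, arXiv:1707.08264.

\bibitem{Ro} T. Roblin, {\it Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Ru} D. Ruelle, {\it An extension of the theory of Fredholm determinants}, Publ. Math. IH\'ES 72 (1990).

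\bibitem{Sa} O. Sarig, {\it Subexponential decay of correlations}, Invent. Math. 150 (2002).

\bibitem{V} P. Vidotto, {\it Ergodic properties of some negatively curved manifolds with infinite measure}, arXiv:1707.06056.

\end{thebibliography}

\end{document}
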